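# The planar stable matching has tail exponent one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be the typical edge length in the stable matching of two independent Poisson processes in $\mathbb R^d$, or in the critical stable allocation of Lebesgue measure to a Poisson process. Holroyd, Pemantle, Peres and Schramm asked for the correct power law for the tail of $X$ when $d\ge2$. We settle the planar case: $\mathbb P(X>r)=r^{-1+o(1)}$. In every dimension we prove $\mathbb P(X>r)\le Cr^{-d/2}$, so $X$ has finite mean exactly when $d\ge3$. For the matching we also improve the known lower bound in every dimension $d\ge 3$.

## 1. Introduction

### 1.1 The models

**Stable matching.** Let $R$ (red) and $B$ (blue) be independent Poisson processes of intensity one in $\mathbb R^d$. In a partial red–blue matching, let $T(x)$ be the distance from $x$ to its partner, with $T(x)=\infty$ if there is none. The matching is *stable* if no red $a$ and blue $b$ satisfy $|a-b|<\min\{T(a),T(b)\}$. Almost surely there is exactly one stable partial matching, and it is perfect [HPPS, Proposition 9].

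**Stable allocation.** Now $R$ is Lebesgue measure, whose points are *sites*, and $B$ is a Poisson process of intensity one, whose points are *centres*. An allocation assigns almost every site to a centre or leaves it unclaimed, and gives each centre volume at most one. A site *desires* a centre if it is unclaimed or is strictly closer to that centre than to its own. A centre *covets* a site if it has volume less than one or owns a more distant site. The allocation is *stable* if no site desires a centre that covets it. Almost surely the stable allocation is unique up to null sets, every centre receives volume one, and almost every site is claimed [HHP1, Theorems 3 and 4].

Each model is a random measure $\pi$ on $\mathbb R^d\times\mathbb R^d$ with marginals $R$ and $B$, whose law is invariant under isometries of $\mathbb R^d$. Let $R_r$ and $B_r$ be the marginals of $\pi$ restricted to $\{|a-b|>r\}$. We call this mass *alive at time $r$*, and put
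$$\mu_r=R_r-B_r,\qquad \nu_r=R_r+B_r .$$
By the mass transport principle, $R_r$ and $B_r$ have the same intensity $\rho(r)$. The typical distance $X$ is defined by $\mathbb P(X>r)=\rho(r)$.

### 1.2 Previous results

The best bounds we know of are the following. They hold for both models.

- Holroyd, Pemantle, Peres and Schramm [HPPS, Theorem 6] proved $\rho(r)\le Cr^{-s(d)}$. Here $s(d)<1$ for all $d$, with $s(1)=1/2$, $s(2)=0.496\ldots$ and $s(3)=0.449\ldots$. Before that, no upper bound was known for $d\ge2$ [HHP2].
- For $d\le2$, $\mathbb EX^{d/2}=\infty$, by Holroyd and Peres [HP].
- For $d\ge3$, $\mathbb EX^d=\infty$, by Hoffman, Holroyd and Peres [HHP1] and by [HPPS].

The first open problem in [HPPS] asks for the correct power law for the stable matching in dimensions $d\ge2$.

### 1.3 New results

**Theorem 1.** In both models, for all $d\ge1$ and $r>0$,
$$\mathbb P(X>r)\le 2^{-1/2}d^{d/4}\,r^{-d/2}.$$

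**Theorem 2.** In both models with $d=2$, there is a constant $C$ such that for all $r\ge2$,
$$\frac{e^{-C\sqrt{\log r}}}{r}\le \mathbb P(X>r)\le\frac1r .$$

**Theorem 3.** For the stable matching with $d\ge3$, $\mathbb EX^s=\infty$ for every $s>d-\frac{3}{3d-5}$.

For the matching, the critical moment $\gamma=\sup\{s:\mathbb EX^s<\infty\}$ is therefore located as follows.

| Dimension | Previously | This paper |
|---|---|---|
| $2$ | $0.496\ldots\le\gamma\le1$ | $\gamma=1$ |
| $3$ | $0.449\ldots\le\gamma\le3$ | $3/2\le\gamma\le9/4$ |
| $d\ge3$ | $s(d)\le\gamma\le d$ | $d/2\le\gamma\le d-\frac3{3d-5}$ |

We expect $\gamma=d/2$ in all dimensions, but we do not prove this for $d\ge3$.

The proof of Theorem 1 also applies to the finite greedy algorithm, which repeatedly matches and removes the closest red–blue pair.

**Theorem 4.** Take $n\ge2$ red and $n$ blue points, independent with a common density on $[0,1]^d$. The edges $e$ of their greedy matching satisfy
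$$\mathbb E\sum_e|e|^p\le C_{d,p}\begin{cases}n^{1-p/d},&0<p<d/2,\\ \sqrt n\,\log n,&p=d/2,\\ \sqrt n,&p>d/2.\end{cases}$$

For uniform points, Ottolini and Steinerberger [OS] obtained the first bound for $p<1/2$ when $d\ge2$, and for $p<1/4$ when $d=1$. They suggested that it should hold for $p<1/2$ when $d=1$. Nearest-neighbour distances show that no matching of uniform points beats the order $n^{1-p/d}$. In particular, for $d\ge3$ the expected total length of their greedy matching is within a constant factor of the optimum.

### 1.4 Method and credit

Our method resembles an idea of Freire, Popov and Vachkovskaia [FPV]. Stability turns a count of mass in a box into a bound on matching distances. This dominates a model with infinite-range dependence by local quantities, which can then be controlled by induction over scales.

They count the original Poisson points, and so need small appetite. We work at criticality and count the mass still alive at time $r$. This gives Theorem 1. Theorem 2 combines a local domination valid at criticality (Lemma 2) with an induction over scales.

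The separation of colours forced by stability is also used in [HPPS], and monotonicity appears in [HHP1]. The prediction that surviving mass is governed by initial fluctuations comes from two-species annihilation [TW, BL]. Following a single discrepancy, as in Lemma 1, is a standard device in that subject [CRS]. The square summation over scales in Section 4 is in the spirit of [AKT]. The count of monotone chains in Section 5 is from [HM].

### 1.5 Standard tools

Call a function of the Poisson points *increasing* if it does not decrease when a red point is added or a blue point is deleted. For a Poisson process $\omega$ with intensity measure $\lambda$ on the space of coloured points, we use three facts from [LP].

- **Poincaré inequality.** $\operatorname{Var}F\le\mathbb E\int (F(\omega+\delta_x)-F(\omega))^2\lambda(dx)$.
- **Harris inequality.** Square-integrable increasing functions have nonnegative covariance.
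- **Mecke formula.** For $f\ge0$, the expected sum of $f(x_1,\dots,x_k,\omega)$ over distinct points of $\omega$ equals $\int\mathbb Ef(x_1,\dots,x_k,\omega+\sum_i\delta_{x_i})\,d\lambda^k$.

We write $|A|$ for volume and $\|\cdot\|_p$ for the $L^p(\mathbb P)$ norm. Constants $c,C>0$ may change from line to line.

## 2. Finite configurations

Consider finitely many labelled red and blue points, whose positions may coincide. Order the red–blue pairs by length, breaking ties by a fixed rule. Configurations being compared always use restrictions of the same order. The greedy algorithm scans the pairs in order and accepts a pair if both its points are still free. The result is stable. Define $R_r,B_r,\mu_r,\nu_r$ using the points with $T>r$.

**Lemma 1 (one discrepancy).** Let $\omega'$ be obtained from $\omega$ by adding one red point or deleting one blue point. At every stage of the scan, the free set of $\omega'$ is obtained from that of $\omega$ by adding one red point or deleting one blue point.

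In particular, $\mu'_r-\mu_r$ is a unit point mass. Moreover $T'\ge T$ on common red points and $T'\le T$ on common blue points.

*Proof.* We use induction along the scan. Let $z$ be the point that is free in only one system. A pair not containing $z$ is treated identically in both systems. A pair $\{z,z'\}$ with $z'$ not free is rejected in both. If $z'$ is free, the pair is accepted only in the system where $z$ is free. Then $z'$ becomes the exceptional point. It has the opposite colour and is free in the other system, as required. ∎

The next lemma bounds the effect of an arbitrary change outside a cube, using just one reference configuration.

**Lemma 2 (local domination).** Let $\omega$ and $\omega'$ agree in a cube $Q$. Call a point $x\in Q$ *exposed* if $T^{\omega'}(x)\ge\operatorname{dist}(x,Q^c)$, and let $S(\omega')$ be the number of exposed points. Then, for all $r$,
$$|\mu_r^\omega(Q)-\mu_r^{\omega'}(Q)|\le S(\omega').$$

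*Proof.* Obtain $\omega_1$ from $\omega'$ by deleting all points outside $Q$ together with their partners. Deleting matched pairs and unmatched points does not affect the other choices of the algorithm. Hence $T^{\omega_1}=T^{\omega'}$ on $\omega_1$. Every deleted point in $Q$ is exposed.

Let $\omega_2$ consist of all red points in $Q$ and all unexposed blue points in $Q$. It arises from $\omega_1$ by restoring the deleted red points of $Q$ and deleting the remaining exposed blue points.

Passing from $\omega'$ to $\omega_1$ raises $\mu_r(Q)$ by at most the number of blue points deleted in $Q$. By Lemma 1, each change from $\omega_1$ to $\omega_2$ raises it by at most one. No exposed point is counted twice, so
$$\mu_r^{\omega_2}(Q)\le\mu_r^{\omega'}(Q)+S(\omega').$$

Lemma 1 also gives $T^{\omega_2}(b)\le T^{\omega'}(b)<\operatorname{dist}(b,Q^c)$ for every blue $b$ in $\omega_2$. Add to $\omega_2$ the red points of $\omega$ outside $Q$, and call the result $\omega_3$. Each blue point is matched before any pair joining it to an added point is scanned, so the matching is unchanged.

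Finally, $\omega_3$ arises from $\omega$ by deleting blue points. Therefore $\mu_r^\omega(Q)\le\mu_r^{\omega_3}(Q)=\mu_r^{\omega_2}(Q)$. Exchanging the colours gives the reverse bound. ∎

### Approximating the infinite models

Let $\Lambda$ be a cube of integer side $n$.

- For the matching, run the greedy algorithm on the points in $\Lambda$.
- For the allocation, divide $\Lambda$ into cubes of side $1/n$ and put a red point in the middle of each. Replace each centre in $\Lambda$ by $n^d$ blue copies. Run the greedy algorithm, and give every point mass $n^{-d}$.

Denote the resulting measures by $R_r^\Lambda$, and so on. In both cases Lemma 1 gives:

> **(D)** Adding one Poisson point in $\Lambda$ changes $\mu_r^\Lambda$ by a probability measure, with sign $+$ for red and $-$ for blue. It changes $\nu_r^\Lambda(A)$ by at most one, for every set $A$.

**Lemma 3.** Let $\Lambda_n$ have side $n$, with $\operatorname{dist}(0,\Lambda_n^c)\to\infty$. For every $r$ and every bounded box $Q$,
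$$R_r^{\Lambda_n}(Q)\to R_r(Q),\qquad B_r^{\Lambda_n}(Q)\to B_r(Q)$$
almost surely and in every $L^p$, $p<\infty$. In the matching, the partner of each point is eventually its stable partner.

*Proof.* Fix a realisation with a unique stable matching or allocation. It suffices to show that every subsequence has a further subsequence with the stated limit.

For the matching, choose a subsequence along which each point either has an eventually constant partner or has $T\to\infty$. The limiting partial matching is stable, since an unstable pair would be unstable for large $n$. So it is the stable matching.

For the allocation, let $t_n(\xi)$ be the largest value of $T$ among the copies of a centre $\xi$. Choose a subsequence with $t_n(\xi)\to t(\xi)\in[0,\infty]$ for every $\xi$. Disregard sites equidistant from two centres. Let $\psi(x)$ be the nearest centre $\xi$ with $|x-\xi|<t(\xi)$, and leave $x$ unclaimed if there is none.

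A grid point $x$ matched to a copy of $\xi$ has $|x-\xi|\le t_n(\xi)$. Conversely, $|x-\xi|<t_n(\xi)$ implies $T(x)\le|x-\xi|$, by stability. So, away from bisectors and the spheres $|x-\xi|=t_n(\xi)$, grid points are assigned by the rule defining $\psi$, with $t_n$ in place of $t$.

For fixed $\xi$ and $x$ in a bounded set, whether this rule selects $\xi$ depends on finitely many centres. By convergence of Riemann sums, the mass assigned to $\xi$ converges vaguely to Lebesgue measure on $\psi^{-1}(\xi)$.

Thus $|\psi^{-1}(\xi)|\le1$, with equality if $t(\xi)<\infty$. Consequently $\xi$ can covet $x$ only if $|x-\xi|<t(\xi)$, and in that case $x$ does not desire $\xi$. So $\psi$ is the stable allocation. The mass in $Q$ matched within distance $r$ involves finitely many centres, which gives the stated limits.

In both models, the variables are bounded by a constant plus the number of Poisson points in $Q$. This gives convergence in $L^p$. ∎

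Taking upper limits along a fixed sequence $\Lambda_n$ defines versions of these quantities on all locally finite configurations. They inherit the monotonicity in Lemma 1, so the Harris inequality applies to them.

## 3. The upper bounds

A red point and a blue point that are both alive at time $r$ and lie within distance $r$ would form an unstable pair. Hence, in both models and in finite configurations,
$$\nu_r(Q)=|\mu_r(Q)|\qquad\text{whenever }\operatorname{diam}Q\le r. \tag{1}$$

**Lemma 4.** For every cube $Q$ and every $r$, $\ \mathbb E\mu_r(Q)^2\le2|Q|$.

*Proof.* Let $\Lambda=[0,n]^d$. Choose $(1-o(1))n^d/|Q|$ disjoint translates $Q_j$ of $Q$, each at distance at least $\sqrt n$ from $\Lambda^c$. Any probability measure $q$ satisfies $\sum_jq(Q_j)^2\le1$. So (D) and the Poincaré inequality give
$$\sum_j\operatorname{Var}\mu_r^\Lambda(Q_j)\le2n^d.$$
One of these variances is therefore at most $(2+o(1))|Q|$. Translate the corresponding cube to $Q$, moving $\Lambda$ with it. Lemma 3 gives $\operatorname{Var}\mu_r(Q)\le2|Q|$. Finally, $\mathbb E\mu_r(Q)=0$. ∎

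*Proof of Theorem 1.* Let $Q$ have side $r/\sqrt d$. By (1) and Lemma 4,
$$2\rho(r)|Q|=\mathbb E|\mu_r(Q)|\le\sqrt{2|Q|}.$$
Thus $\rho(r)\le(2|Q|)^{-1/2}$, which is the claim. ∎

*Proof of Theorem 4.* For $r\le\sqrt d$, partition $[0,1]^d$ into $m\le Cr^{-d}$ cubes $Q_j$ of diameter at most $r$. There are almost surely no ties, so colour symmetry gives $\mathbb E\mu_r(Q_j)=0$.

By Lemma 1, resampling one of the $2n$ points changes $\mu_r$ by a difference of two unit point masses. The Efron–Stein inequality therefore gives
$$\sum_j\mathbb E\mu_r(Q_j)^2\le\tfrac12\cdot2n\cdot2=2n.$$
By (1) and Cauchy–Schwarz, the expected number of edges longer than $r$ is at most $\frac12\sqrt{2nm}$. Hence
$$\mathbb E\sum_e|e|^p\le\int_0^{\sqrt d}p\,r^{p-1}\min\{n,\,C\sqrt n\,r^{-d/2}\}\,dr .$$
Splitting the integral at $n^{-1/d}$ gives the three bounds. ∎

## 4. The planar lower bound

Let $d=2$, in either model. Put $Q_r=[0,r/2)^2$ and
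$$F_r=\nu_r(Q_r)=|\mu_r(Q_r)|,\qquad v(r)=\|F_r\|_2/r .$$
We bound the fourth moment of $F_r$ from above and its second moment from below.

**Lemma 5.** For $r\ge2$, $\ \|F_r\|_4\le Cr\log r$.

*Proof.* Write $Q=Q_r$ and $Q^{(s)}=\{x\in Q:\operatorname{dist}(x,Q^c)\le s\}$. Work first in the approximation on $\Lambda_n\supset Q$, omitting the superscript.

An exposed point whose distance from $Q^c$ lies in $(2^j,2^{j+1}]$ is alive at time $2^j$. So the exposed mass is at most
$$\bar S=(R+B)(Q^{(1)})+\sum_{0\le j\le\log_2r}\nu_{2^j}\big(Q^{(2^{j+1})}\big).$$
Theorem 1 and Lemma 3 give $\mathbb E\bar S\le Cr\log r$ for large $n$. By (D), adding a Poisson point changes $\bar S$ by at most $C\log r$.

Every point of $Q$ alive at time $r$ is exposed. Lemma 2 thus gives $|\mu_r^\omega(Q)|\le2\bar S(\omega')$ whenever $\omega$ and $\omega'$ agree in $Q$. Averaging over the part of $\omega'$ outside $Q$ yields
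$$|\mu_r(Q)|\le2G,\qquad G=\mathbb E[\bar S\mid\text{the Poisson points in }Q].$$

The variable $G$ depends on a Poisson process of total intensity at most $r^2/2$, and adding a point changes it by at most $C\log r$. The Poincaré inequality gives $\mathbb EG^2\le Cr^2\log^2r$. Applied to $G^2$, it gives
$$\operatorname{Var}(G^2)\le Cr^2\big(\log^2r\;\mathbb EG^2+\log^4r\big)\le Cr^4\log^4r .$$
So $\|G\|_4\le Cr\log r$. Now let $n\to\infty$. ∎

**Lemma 6.** For dyadic $r\ge2$, $\ v(r)\ge e^{-C\sqrt{\log r}}$.

*Proof.* Let $g_L(x)=(2\pi L^2)^{-1}e^{-|x|^2/(2L^2)}$. Measure the fluctuation at time $r$ and spatial scale $L$ by
$$w_r(L)=L\,\|(g_L*\mu_r)(0)\|_2 .$$

*Step 1: monotonicity in $L$.* Let $\Gamma_r$ be the reduced covariance measure of $\mu_r$, defined by
$$\mathbb E[\mu_r(f)\mu_r(f')]=\iint f(x)f'(x+z)\,dx\,\Gamma_r(dz).$$
The variables $\mu_r(Q)$ are increasing and centred. The Harris inequality gives $\mathbb E[\mu_r(Q)\mu_r(Q')]\ge0$ for all boxes $Q,Q'$, so $\Gamma_r\ge0$. Since
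$$w_r(L)^2=\frac1{4\pi}\int e^{-|z|^2/(4L^2)}\,\Gamma_r(dz),$$
the function $w_r$ is nondecreasing.

We also have
$$v(r)\le Cw_r(r),\qquad w_r(L)\le C\frac Lr\,v(r)\quad(L\ge r). \tag{2}$$
The first bound follows from $\mathbb EF_r^2\le|Q_r|\,\Gamma_r(\{|z|\le r\})$. For the second, tile the plane by translates $Q$ of $Q_r$. Then use Minkowski's inequality and $\sum_Q\sup_Qg_L\le Cr^{-2}$.

*Step 2: the change from time $r$ to time $2r$.* Define the stationary vector-valued measure
$$J=\int_{r<|a-b|\le2r}\int_0^1(a-b)\,\delta_{b+u(a-b)}\,du\;\pi(da,db).$$
Then $\mu_r-\mu_{2r}=-\operatorname{div}J$. The total variation of $J$ on a tile is at most $2r$ times the $R_r$-mass within distance $2r$ of that tile. By Minkowski's inequality,
$$\|(g_r*J)(0)\|_2\le Cv(r).$$

Let $\sigma$ be the sum of the spectral measures of the two components of the stationary field $g_r*J$. Its total mass is at most $Cv(r)^2$. For $L>r$ we have $g_L=g_{\sqrt{L^2-r^2}}*g_r$, and hence
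$$\big(w_r(L)-w_{2r}(L)\big)^2\le L^2\,\mathbb E\big[\operatorname{div}(g_L*J)(0)^2\big]\le2L^2\int|\theta|^2e^{-(L^2-r^2)|\theta|^2}\sigma(d\theta).$$
For every $\theta$, $\int_r^\infty2L|\theta|^2e^{-(L^2-r^2)|\theta|^2}dL\le1$. Together with (2), this gives
$$\int_r^\infty\big(w_r(L)-w_{2r}(L)\big)^2\,\frac{dL}L\le C\,w_r(r)^2. \tag{3}$$

*Step 3: induction over scales.* Fix $n$. For integers $0\le t<n$ put
$$M_t=\Big(\frac1{n-t}\int_t^n w_{2^t}(2^u)^2\,du\Big)^{1/2}.$$
Step 1 gives $M_t\ge w_{2^t}(2^t)$. It also shows that the average of $w_{2^{t+1}}(2^u)^2$ over $[t+1,n]$ is at least its average over $[t,n]$. By the triangle inequality in $L^2([t,n])$ and (3), for $t+1<n$,
$$M_{t+1}\ge M_t-\frac{C_1w_{2^t}(2^t)}{\sqrt{n-t}}\ge M_t\Big(1-\frac{C_1}{\sqrt{n-t}}\Big).$$

Fix an integer $K\ge\max\{1,4C_1^2\}$, and choose $n$ so that $r=2^{n-K}$. Using $1-x\ge e^{-2x}$ on $[0,1/2]$, we obtain
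$$M_{n-K}\ge w_1(1)\,e^{-4C_1\sqrt n}.$$
Here $w_1(1)>0$ by (2), because $\rho(1)$ is at least the probability that a unit ball contains no blue point. On the other hand, Step 1 gives $M_{n-K}\le w_r(2^Kr)\le C2^Kv(r)$. The lemma follows. ∎

*Proof of Theorem 2.* The upper bound is Theorem 1. For the lower bound, Hölder's inequality gives $\mathbb EF_r^2\le(\mathbb EF_r)^{2/3}(\mathbb EF_r^4)^{1/3}$. For dyadic $r\ge2$, Lemmas 5 and 6 then yield
$$\frac{r^2}{2}\rho(r)=\mathbb EF_r\ge\frac{\|F_r\|_2^3}{\|F_r\|_4^2}\ge\frac{c\,r\,e^{-C\sqrt{\log r}}}{\log^2r}.$$
Enlarging $C$ absorbs the logarithm and the constant. Since $\rho$ is nonincreasing, the bound extends to all $r\ge2$. ∎

## 5. The lower bound in higher dimensions

We prove Theorem 3 by contradiction. If it fails, Markov's inequality gives a number $\beta$ with
$$0<\beta<\frac3{3d-5},\qquad \rho(r)\le Cr^{\beta-d}\quad(r\ge1). \tag{4}$$
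Assume (4) throughout this section, and put $k=d-2$. Then $\beta<d/2$ and $2k\beta<d$.

We will add about $L^{d/2}$ red points to a box of side $L$. Under (4), most of the resulting discrepancies must travel a distance of order $L$ along short edges. That requires more near-ties between distances than are available.

### 5.1 Moments

**Lemma 7.** If $r\ge1$ and $Q$ is a cube of side $r$, then $\mathbb EB_r(Q)^{2k}\le Cr^{2k\beta}$. The same holds for $R_r$.

*Proof.* Let $s=2^jr$ with $j\ge1$, and put
$$Y=\sum_{i=0}^{j-1}R_{2^ir}\big(\{x:\operatorname{dist}(x,Q)\le2^{i+1}r\}\big).$$
The partner of any blue point of $Q$ with $r<T\le s$ is counted in $Y$. So $B_r(Q)-B_s(Q)\le Y$. By (4), $\mathbb EY\le C_2s^\beta$.

Let $y=4C_2s^\beta$. The events $\{Y\le y/2\}$ and $\{B_r(Q)\ge y\}$ are both decreasing, and the first has probability at least $1/2$. By the Harris and Markov inequalities,
$$\tfrac12\mathbb P\big(B_r(Q)\ge4C_2r^\beta2^{j\beta}\big)\le\mathbb P\big(B_s(Q)\ge y/2\big)\le\frac{2r^d\rho(s)}{y}\le C2^{-jd}.$$
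Sum over $j$, using $2k\beta<d$. Colour symmetry gives the statement for $R_r$. ∎

By Minkowski's inequality, the same bounds hold for balls of radius $O(r)$.

### 5.2 Near-ties

For $r\ge1$ and $h>0$, let $U$ be the set of $x$ for which there are distinct $b,b'\in B_r$ such that

- both $b$ and $b'$ lie within distance $4r$ of $x$, and
- $x$ lies within distance $h$ of the bisecting hyperplane of $b$ and $b'$.

Call the points of $R_r$ in $U$ *tied*. Write $(N)_k=N(N-1)\cdots(N-k+1)$.

We need the Radon transform inequality of Oberlin and Stein [ObS]. For indicator functions it states that
$$\int\operatorname{area}(E\cap H)^{d+1}\,dH\le C|E|^d .$$
Here $dH$ is the isometry-invariant measure on affine hyperplanes, and area means $(d-1)$-dimensional measure. Since also $\int\operatorname{area}(E\cap H)\,dH=C|E|$, Hölder's inequality gives
$$\int\operatorname{area}(E\cap H)^k\,dH\le C|E|^{1+(k-1)(d-1)/d}\le C(1+|E|^k). \tag{5}$$

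**Lemma 8.** Let $V$ be a ball of radius $40kr$, and let $N(V)$ be the number of tied points in $V$. Then
$$\mathbb E\,(N(V))_k\le C\,r^{3k\beta-1}h^k .$$

*Proof.* Define
$$A=\{x:\ |x-b|>\min(T(b),r)\text{ for every blue }b\}.$$
Add red points at $x_1,\dots,x_k$. They are all alive at time $r$ if and only if they all lie in $A$, and in that case $B_r$ is unchanged. Indeed, in a finite configuration without ties, either condition says that each pair $\{x_i,b\}$ of length at most $r$ is scanned after $b$ has been matched. Lemma 3 transfers this to the infinite model for almost every $(x_1,\dots,x_k)$.

The Mecke formula now gives, for bounded $W$,
$$\mathbb E(R_r(W))_k=\mathbb E|A\cap W|^k,\qquad \mathbb E(N(V))_k=\mathbb E|A\cap U\cap V|^k. \tag{6}$$

The event $\{x_1,\dots,x_k\in A\}$ is increasing and $\{x_1,\dots,x_k\in U\}$ is decreasing. By the Harris inequality, the last expectation in (6) can only increase if $A$ is replaced by a copy independent of $U$.

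The set $U\cap V$ is covered by at most $B_r(V')^2$ slabs of width $2h$, where $V'$ is the concentric ball of twice the radius. Condition on these slabs, slice them into hyperplanes, and apply Minkowski's inequality. This gives
$$\mathbb E(N(V))_k\le\mathbb E\big[B_r(V')^{2k}\big]\,(2h)^k\,\kappa,\qquad \kappa=\mathbb E\operatorname{area}(A\cap\Delta)^k,$$
where $\Delta$ is a $(d-1)$-dimensional disc of radius $40kr$. By isometry invariance, $\kappa$ does not depend on the choice of disc.

The hyperplanes meeting $V$ have measure $cr$, and each contains such a disc inside $V'$. By (5), (6) and Lemma 7,
$$cr\kappa\le\mathbb E\int\operatorname{area}(A\cap V'\cap H)^k\,dH\le C\big(1+\mathbb E|A\cap V'|^k\big)\le Cr^{k\beta}.$$
Since $\mathbb EB_r(V')^{2k}\le Cr^{2k\beta}$ by Lemma 7, the result follows. ∎

### 5.3 Proof of Theorem 3

Let $L$ be large and put $m=L^{d/2}$. To the Poisson configuration $\omega$ add an independent red Poisson process $\Pi$ of intensity $L^{-d/2}$ on $[0,L]^d$, obtaining $\omega'$. The expected number of added points is $m$.

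The law of $\omega'$ has a density with respect to that of $\omega$, and this density has second moment $\exp(L^{-d}L^d)=e$. So for every event $E$,
$$\mathbb P(\omega'\in E)\le\big(e\,\mathbb P(\omega\in E)\big)^{1/2}. \tag{7}$$
In particular, both stable matchings are almost surely perfect. Write $T$ and $T'$ for their edge lengths. Below, "alive" and "tied" always refer to $\omega$.

*Step 1: alternating paths.* From each $a_0\in\Pi$ form the path $a_0,b_1,a_1,b_2,\dots$, where $b_{i+1}$ is the partner of $a_i$ in $\omega'$ and $a_i$ is the partner of $b_i$ in $\omega$. These paths are components of the union of the two matchings. They are infinite, self-avoiding and disjoint.

By monotonicity, $T'(b_i)\le T(b_i)=T(a_i)\le T'(a_i)$. So edge lengths are nondecreasing along each path.

For $i\ge1$, call $(b_i,a_i,b_{i+1})$ a *move*, and put
$$\ell_i=|a_i-b_i|,\qquad \ell_i'=|a_i-b_{i+1}|,\qquad \delta_i=|b_{i+1}-b_i|\le2\ell_i'.$$
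We call $\delta_i$ its *displacement*.

Let $W$ be the $5L$-neighbourhood of $[0,L]^d$. Stop each path just before it first leaves $W$ or uses an edge longer than $L$. Let $Z$ be the total displacement of all moves completed by the stopped paths.

*Step 2: $Z$ is large.* By (4), the expected number of points in $W$ with $T>L$ is $O(L^\beta)=o(m)$. Apply Markov's inequality and (7). With probability tending to one, at most $m/4$ points of $W$ have $T>L$ or $T'>L$, while $\Pi$ has at least $3m/4$ points.

On this event, at least $m/2$ paths leave $W$ using only edges of length at most $L$. On such a path, $b_1$ is within $L$ of $a_0$. The last blue vertex before the exit is within $2L$ of the first vertex outside $W$. So the completed moves have total displacement at least $2L$. Therefore
$$\liminf_{L\to\infty}\frac{\mathbb EZ}{mL}\ge1. \tag{8}$$

*Step 3: two bounds at each scale.* For dyadic $r$ with $1\le r\le L$, let $Z_r$ be the contribution to $Z$ of the moves with $2r<\ell_i'\le4r$. Each has displacement at most $8r$, and their endpoints $b_{i+1}$ are distinct points of $B_r$ in $W$. By (4),
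$$\mathbb EZ_r\le CL^dr^{1+\beta-d}. \tag{9}$$

We claim also that for every $h>0$,
$$\mathbb EZ_r\le C\,\frac{mr^2}{h}+CL^dr^{3k\beta-d}h^k. \tag{10}$$
For $h>r$ this follows from (9), so assume $h\le r$.

On each path the moves counted in $Z_r$ are consecutive. Discard the first, at a cost of at most $8r$. Every remaining move has $\ell_i\ge\ell'_{i-1}>2r$, so its three points are alive at time $r$.

The distance from $a_i$ to the bisector of $b_i$ and $b_{i+1}$ is $(\ell_i'^2-\ell_i^2)/(2\delta_i)$. Hence, if $a_i$ is not tied,
$$\delta_i\le\frac{\ell_i'^2-\ell_i^2}{2h}.$$
Edge lengths are nondecreasing and at most $4r$. So the untied moves on one path have total displacement at most $8r^2/h$.

Cut the remaining moves of the path into consecutive blocks of displacement between $16kr$ and $24kr$, leaving a remainder of displacement less than $16kr$. A block with fewer than $k$ tied red points gets at least half its displacement from untied moves. Such blocks, the remainder and the discarded move together contribute at most $Cr^2/h$ per path. This gives the first term of (10).

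Every other block contains $k$ tied points within distance $32kr$ of one another, and different blocks have different red points. Choose $O((L/r)^d)$ deterministic balls $V$ of radius $40kr$ so that every subset of $W$ of diameter at most $32kr$ lies in one of them. The number of these blocks is at most $\sum_V(N(V))_k$, and each contributes at most $24kr$. Lemma 8 gives the second term of (10).

*Step 4: $Z$ is small.* Take $h=r^{2+\eta}/L$, where $\eta>0$. The minimum of (9) and the second term of (10) is at most their geometric mean. Since $k=d-2$, this gives
$$\mathbb EZ_r\le C\,mL\Big(r^{-\eta}+r^{(-3+(3d-5)\beta+k\eta)/2}\Big).$$
By (4), we can fix $\eta$ so small that $\mathbb EZ_r\le C\,mL\,r^{-\eta}$.

Fix a dyadic $r_0\ge1$. It remains to bound the moves with $\ell_i'\le2r_0$. Consider self-avoiding paths with $n$ edges that start at a given location, continue through points of $\omega$, and have nondecreasing edge lengths at most $2r_0$. By the Mecke formula, their expected number is at most $(Cr_0^d)^n/n!$. This is summable in $n$, and $\Pi$ is independent of $\omega$. So these moves contribute at most $C(r_0)\,m$ to $\mathbb EZ$.

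Summing over dyadic $r\ge r_0$, we conclude that
$$\limsup_{L\to\infty}\frac{\mathbb EZ}{mL}\le Cr_0^{-\eta}.$$
For large $r_0$ this contradicts (8). Hence (4) is impossible, and Theorem 3 is proved. ∎
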